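\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Inj}{\textup{Inj}}
\newcommand{\Res}{\textup{Res}}
\newcommand{\dep}{\textup{dp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Quantum Speedups for Symmetric Problems]
{Optimal Quantum Speedups for Symmetric Problems\\ on Strings, Graphs and Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

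\begin{abstract}
We study how many queries a quantum algorithm can save when its input is an array indexed
by $k$-tuples from $[n]$ and the answer is unchanged by relabeling $[n]$. Our approach
carries the symmetry reduction of Raymond, Saunderson, Singh and Thomas over from sums of
squares to the states of query algorithms.

We prove that $T$ quantum queries can be replaced by reading the input on $O(k^2T^2)$
random elements of $[n]$, whatever the value of $n$. For $k=1$ this gives
$R(f)=O(Q(f)^2)$ for every permutation-invariant partial function over any alphabet, as
conjectured by Aaronson and Ambainis, improving the cubic bound of Chailloux. For
properties of $k$-uniform hypergraphs it lowers the exponent from $3k$ to $2k$, and we
show that $2k$ is optimal. In particular, the optimal exponent for partial graph
properties is four.
\end{abstract}

\maketitle

\section{Introduction}

A basic goal of quantum query complexity is to understand which problems admit large
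quantum speedups. Problems with a promise on the input can have exponential speedups, but
many natural problems, such as finding collisions, estimating statistics of a list, or
testing a property of a graph, have so much symmetry that this is impossible. In this
paper, we determine the largest speedup that is compatible with the action of the
symmetric group on $k$-tuples.

Some notation is needed to state the problem. Let $\Sigma$ be a finite alphabet. An
\emph{array} is a map $x:[n]^k\to\Sigma$. For an injection $\rho:[N]\to[n]$, let $x^\rho$
be the array on $[N]^k$ given by
\[ x^\rho(i_1,\ldots,i_k):=x(\rho(i_1),\ldots,\rho(i_k)). \]
A function $f$ defined on some set of arrays is \emph{symmetric} if, for every $x$ in its
domain and every $\pi\in\fS_n$, the array $x^\pi$ is in its domain and $f(x^\pi)=f(x)$.
For $k=1$, these are the permutation-invariant functions of strings. A $k$-uniform
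hypergraph, that is, a point of the $k$-subset hypercube $\{0,1\}^{\binom nk}$, is
represented by its adjacency array, and a symmetric Boolean function of such arrays is a
(partial) \emph{hypergraph property}. We write $Q(f)$ and $R(f)$ for the quantum and
randomized query complexities of $f$ with error at most $1/3$.

Answering a question of Watrous, Aaronson and Ambainis \cite{AA} proved that
$R(f)=O(Q(f)^7\,\textup{polylog}\,Q(f))$ when $k=1$ and $f$ is also invariant under
permutations of $\Sigma$. They conjectured that the truth is $R(f)=O(Q(f)^2)$, and proved
this for a two-letter alphabet. Chailloux \cite{Chailloux} obtained $R(f)=O(Q(f)^3)$ for
every alphabet, with no symmetry assumption on $\Sigma$. Ben-David, Childs, Gily\'en,
Kretschmer, Podder and Wang \cite{BCGKPW} extended his argument to show that
$R(f)=O(Q(f)^{3k})$ for properties of $k$-uniform hypergraphs. To our knowledge, these
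are the best previous bounds.

Both \cite{Chailloux} and \cite{BCGKPW} relabel the input by a random permutation, and
then replace the permutation by a random function with only $N$ values. By results of
Zhandry \cite{Zhandry15}, an algorithm with $T$ queries does not notice the change if $N$
is a large multiple of $T^3$. This approach cannot go below the cube, because a collision
in such a function can be found with $O(N^{1/3})$ queries \cite{BHT}.

A different reduction to a bounded number of vertices was found by Raymond, Saunderson,
Singh and Thomas \cite{RSST} in their study of symmetric sums of squares on $k$-subset
hypercubes. They observed that polynomials of degree $d$ involve only the irreducible
representations of $\fS_n$ with at most $kd$ boxes below the first row. They then avoided
constructing bases for these representations by working with redundant spanning sets,
made of vectors fixed by the row groups of hook tableaux. Each such vector refers to a few
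labeled vertices and averages over the rest, so the size of the resulting description does
not grow with $n$. This idea is our starting point.

\subsection{Our results}
Our main result, Theorem~\ref{thm:main}, says that the output of any algorithm with $T$
quantum queries, run on a randomly relabeled input, can be sampled classically up to total
variation distance $8kT/\sqrt N$ after reading the input on $N$ random elements of $[n]$.
The bound depends on neither $n$ nor $\Sigma$. It follows that
\[ R(f)\le \big(Ck^2Q(f)^2\big)^k \]
for every symmetric $f$, where $C$ is an absolute constant. The case $k=1$ proves the
conjecture of Aaronson and Ambainis, again with no symmetry assumption on $\Sigma$.

Our second result, Theorem~\ref{thm:separation}, is a matching lower bound. For every
$k\ge2$ and $\delta>0$ there are properties of $k$-uniform hypergraphs with
$R(f)\ge Q(f)^{2k-\delta}$. Together with Grover search for $k=1$, this shows that the
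optimal exponent is $2k$ for every $k$.

To prove the main result, we show that the hook-invariant vectors form a tight frame,
whose constant barely changes when one more position is labeled. We expand the state of
the algorithm in this frame. Each query then becomes, up to a small error, an operation
that averages over one vertex at a time, and such an average can be estimated from a
sample.

Several ingredients come from earlier work. The operators $C_i$ in
Section~\ref{sec:hook} are those of Zhandry's compressed oracle \cite{Zhandry19}, in the
version for injective databases used by Carolan \cite{Carolan}. Representations with a
long first row were used to analyze permutation oracles in \cite{AMRR,Rosmanis}.
Replacing an exact average by an empirical one is the idea behind reflecting about a state
using copies of it \cite{JLS}. Quadratic relations between samples and queries are known
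for block-encodings and state-preparation oracles \cite{WZ,TWZ}. Those results let the
simulator choose the oracle among many that encode the same state, so they do not apply
directly to an algorithm that reads the entries of a fixed string.

\subsection{Organization of the paper}
Section~\ref{sec:sym} sets up the action of $\fS_n$ on the state of an algorithm and
computes the frame constants. One estimate for these constants is deferred to
Appendix~\ref{app}. In Section~\ref{sec:hook}, we define hook expansions and prove the two
approximation lemmas on which the simulation rests. The main theorem is proved in
Section~\ref{sec:simulation}, and is applied to strings and hypergraphs in
Section~\ref{sec:examples}. Section~\ref{sec:separation} contains the lower bound, and
Section~\ref{sec:discussion} summarizes the method and its limits.

\section{Symmetrized query algorithms}\label{sec:sym}

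In this section, we regard the state of an algorithm on the input $x^\pi$ as a function of
$\pi$. We identify the partitions that occur in this function, and show that each isotypic
component can be recovered from its averages over hook row groups.

\subsection{Preliminaries}
A quantum query algorithm $\cA$ has a finite-dimensional workspace
$\cW=\bigoplus_{\bi\in[n]^k}\cW_\bi$. On input $x$, a query acts on $\cW_\bi$ by a unitary
$O_{\bi,x(\bi)}$ that depends only on $\bi$ and $x(\bi)$. This includes the usual oracle,
its inverse, and their controlled versions. The algorithm starts in a unit vector
$w_0\in\cW$ and repeats the following for $t=1,\ldots,T$: make a query, then apply a
unitary $U_t$ that does not depend on $x$. It ends with a fixed projective measurement,
whose distribution we denote by $\cA(x)$.

For a finite set $X$, let $L^2(X)$ be the space of functions $X\to\cW$, with squared norm
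the uniform average of $\|v(\cdot)\|^2$. Put $\cH:=L^2(\fS_n)$. We call the arguments of
$\pi\in\fS_n$ \emph{positions} and its values \emph{vertices}. The group $\fS_n$ acts
unitarily on $\cH$ by $(\sigma v)(\pi):=v(\pi\circ\sigma)$.

For $D\subseteq[n]$, let $P_D$ be the average of this action over $\fS_{[n]\setminus D}$,
the row group of a hook tableau with tail $D$. Thus $P_Dv$ is the conditional expectation
of $v$ given $\pi|_D$, and $P_D$ is the orthogonal projection onto the functions of
$\pi|_D$. Let $\Inj(D,[M])$ be the set of injections $D\to[M]$. We identify $P_D\cH$
isometrically with $L^2(\Inj(D,[n]))$, and set
\[ \cH_{\le d}:=\sum_{|D|\le d}P_D\cH . \]

\begin{lemma}\label{lem:degree}
Fix $x$, and let $\psi_t(\pi)$ be the state of $\cA$ on input $x^\pi$ after $t$ queries.
Then $\psi_t\in\cH_{\le kt}$.
\end{lemma}

\begin{proof}
The function $\psi_0$ is constant. A query multiplies the $\cW_\bi$-component by a matrix
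that depends only on the values of $\pi$ at the entries of $\bi$, and $U_t$ does not
depend on $\pi$.
\end{proof}

\subsection{Partitions needed by a query algorithm}
For $\lambda=(\lambda_1,\lambda_2,\ldots)\vdash m$, let $S_\lambda$ be the corresponding
irreducible module of $\fS_m$ and $n_\lambda$ its dimension. The \emph{depth} of $\lambda$
is $\dep(\lambda):=m-\lambda_1$. We use the branching rule and the hook length formula
\cite{Sagan}. Repeated application of the branching rule shows that the subspace of
$S_\lambda$ fixed by $\fS_{m-j}$ has dimension
\begin{equation}\label{eq:fixed}
0\ \text{ if } j<\dep(\lambda),\qquad
n_\mu\ \text{ if } j=\dep(\lambda),\quad\text{where }\mu:=(\lambda_2,\lambda_3,\ldots).
\end{equation}

For the rest of this section, fix $I\subseteq[n]$ and put $m:=n-|I|$. We write
$v=\sum_{\lambda\vdash m}v_\lambda$ for the isotypic decomposition of $v\in\cH$ under
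$\fS_{[n]\setminus I}$. If $D\supseteq I$, then $P_D$ lies in the group algebra of
$\fS_{[n]\setminus I}$, so it commutes with the isotypic projections. By
\eqref{eq:fixed},
\begin{equation}\label{eq:vanish}
P_Dv_\lambda=0\qquad\text{if } D\supseteq I \text{ and } |D\setminus I|<\dep(\lambda).
\end{equation}
The next lemma is the analog in our setting of the restriction on partitions in
\cite[Section~2.3]{RSST}.

\begin{lemma}\label{lem:depth}
If $v\in\cH_{\le d}$, then $v_\lambda=0$ whenever $\dep(\lambda)>d$.
\end{lemma}

\begin{proof}
By linearity, we may assume that $v=P_Dv$ with $|D|\le d$. Then $v=P_{D\cup I}v$, so
$v_\lambda=P_{D\cup I}v_\lambda$, and \eqref{eq:vanish} applies.
\end{proof}

\subsection{Tight frames from hook row groups}
Let $\lambda$ and $\mu$ be as in \eqref{eq:fixed}, and let $\mu'_c$ be the length of the
$c$th column of $\mu$. Define
\begin{equation}\label{eq:g}
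g(\lambda):=\prod_{c=1}^{\mu_1}\Big(1+\frac{\mu'_c}{\lambda_1-c+1}\Big),
\end{equation}
with $g(\lambda)=1$ if $\mu$ is empty.

\begin{proposition}\label{prop:frame}
For every $v\in\cH$ and $\lambda\vdash m$,
\[ \sum_{\substack{D\supseteq I\\ |D\setminus I|=\dep(\lambda)}}P_Dv_\lambda
   =g(\lambda)\,v_\lambda . \]
\end{proposition}

\begin{proof}
Let $j=\dep(\lambda)$. The sum of the $P_D$ is central in the group algebra of
$\fS_{[n]\setminus I}$, so it acts on $S_\lambda$ as a scalar. Taking traces and using
\eqref{eq:fixed}, we see that this scalar is $\binom mj n_\mu/n_\lambda$. The hook lengths
of $\lambda$ below the first row are those of $\mu$, and their product is $j!/n_\mu$. The
hook length in the first row and column $c$ is $\lambda_1-c+1+\mu'_c$. Hence their product
over the first row is $(m-j)!\,g(\lambda)$, and the hook length formula gives
$n_\lambda=\binom mj n_\mu/g(\lambda)$.
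\end{proof}

\begin{example}
For $\lambda=(m-1,1)$, the subspaces of $S_\lambda$ fixed by the point stabilizers are the
$m$ lines through the vertices of a regular simplex in dimension $m-1$. The projections
onto these lines add up to $\frac m{m-1}$ times the identity, in agreement with
\eqref{eq:g}.
\end{example}

We will need to know how $g$ changes when a box is removed. The following estimate is
proved in Appendix~\ref{app}. Its key feature is that the depth does not appear in the
numerator.

\begin{lemma}\label{lem:ratio}
Suppose $d\ge1$, $m\ge3d$, and $\lambda\vdash m$ has depth at most $d$. Let
$\kappa\vdash m-1$ be obtained by removing a box from $\lambda$, and put
\[ r(\lambda,\kappa):=\begin{cases}
g(\lambda)/g(\kappa)&\text{if the box is in the first row},\\
g(\kappa)/g(\lambda)&\text{otherwise}.
\end{cases} \]
Then $0\le 1-r(\lambda,\kappa)\le 1/(m-2d)$.
\end{lemma}

\section{Hook expansions and compression operators}\label{sec:hook}

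We now record a vector of $\cH$ by listing its hook averages. We show that labeling one
more position changes this list by an explicit unitary, up to a small error, and that this
unitary can be approximated using a sample of the vertices.

\subsection{Hook expansions}
For $M\le n$, define the orthogonal direct sum
\[ \cM_M:=\bigoplus_{D\subseteq[n],\ |D|\le M}L^2(\Inj(D,[M])). \]
We write $F_D$ for the component of $F\in\cM_M$ in the \emph{sector} $D$. Note that
positions still range over $[n]$, while vertices range over $[M]$.

\begin{definition}
For $I\subseteq[n]$, the \emph{hook expansion} $\Theta_I:\cH\to\cM_n$ is given by
\[ (\Theta_Iv)_D:=\sum_{\lambda:\ \dep(\lambda)=|D\setminus I|}
   g(\lambda)^{-1/2}P_Dv_\lambda\qquad\text{for }D\supseteq I, \]
and $(\Theta_Iv)_D:=0$ otherwise. Here the isotypic components are taken under
$\fS_{[n]\setminus I}$.
\end{definition}

The vectors $P_Dv_\lambda$ for distinct $\lambda$ are orthogonal, so
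Proposition~\ref{prop:frame} shows that $\Theta_I$ is an isometry. By
Lemma~\ref{lem:depth}, if $v\in\cH_{\le d}$, then $\Theta_Iv$ is supported on sectors of
size at most $d+|I|$.

Fix a position $i$, and write $D^+:=D\cup\{i\}$. If $i\notin D$ and $|D|<M$, then
$L^2(\Inj(D,[M]))$ sits isometrically inside $L^2(\Inj(D^+,[M]))$, as the functions that
ignore the image of $i$. The orthogonal projection $\Pi$ onto this subspace averages the
image of $i$ over the $M-|D|$ unused vertices. When $M=n$, we have $\Pi P_{D^+}v=P_Dv$.

\begin{definition}
The \emph{compression operator} $C_i$ on $\cM_M$ is given by
\[ (C_iF)_D:=\Pi F_{D^+},\qquad (C_iF)_{D^+}:=F_D+F_{D^+}-\Pi F_{D^+} \]
for all $D\not\ni i$ with $|D|<M$. The sectors $D\not\ni i$ with $|D|=M$ are left
unchanged.
\end{definition}

Thus $C_i$ exchanges two copies of $L^2(\Inj(D,[M]))$ and fixes their orthogonal
complement. In particular, it is a unitary involution.

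\subsection{Labeling one more position}

\begin{lemma}\label{lem:open}
Let $i\notin I$, $d\ge 1$ and $m:=n-|I|\ge3d$. Then for every $v\in\cH_{\le d}$,
\[ \|C_i\Theta_Iv-\Theta_{I^+}v\|^2\le\frac{2}{m-2d}\,\|v\|^2 . \]
\end{lemma}

\begin{proof}
The isotypic projections for $\fS_{[n]\setminus I}$ and $\fS_{[n]\setminus I^+}$ commute.
Hence there is an orthogonal decomposition $v=\sum v_{\lambda,\kappa}$, where
$v_{\lambda,\kappa}$ has type $\lambda$ under the first group and type $\kappa$ under the
second. By the branching rule and Lemma~\ref{lem:depth}, only pairs as in
Lemma~\ref{lem:ratio} occur. We claim that each $u=v_{\lambda,\kappa}$ satisfies
\begin{equation}\label{eq:diag}
\Theta_{I^+}^*\,C_i\,\Theta_I\,u=\sqrt{r(\lambda,\kappa)}\;u .
\end{equation}

Let $\cD_a$ be the family of sets $D$ with $I\subseteq D\subseteq[n]\setminus\{i\}$ and
$|D\setminus I|=a$. Regarding the components of $F\in\cM_n$ as elements of $\cH$, we have
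\begin{equation}\label{eq:adjoint}
\Theta_{I^+}^*F=\sum_{\nu\vdash m-1}g(\nu)^{-1/2}
\Big(\sum_{D\in\cD_{\dep(\nu)}}F_{D^+}\Big)_{\nu},
\end{equation}
where the subscript $\nu$ denotes the isotypic projection for $\fS_{[n]\setminus I^+}$.
Put $j=\dep(\lambda)$ and $F=C_i\Theta_Iu$. The vector $\Theta_Iu$ is supported on the
sectors $D$ with $D\in\cD_j$ and $D^+$ with $D\in\cD_{j-1}$. For $D\in\cD_{j-1}$, we have
$\Pi P_{D^+}u=P_Du=0$ by \eqref{eq:vanish}. Therefore,
\[ F_{D^+}=g(\lambda)^{-1/2}\cdot\begin{cases}
P_Du&\text{if }D\in\cD_j,\\
P_{D^+}u&\text{if }D\in\cD_{j-1},\\
0&\text{otherwise}.
\end{cases} \]
Moreover, Proposition~\ref{prop:frame} for $I$ and $\lambda$ reads
\begin{equation}\label{eq:split}
\sum_{D\in\cD_j}P_Du+\sum_{D\in\cD_{j-1}}P_{D^+}u=g(\lambda)\,u .
\end{equation}

Suppose first that the removed box is in the first row, so that $\dep(\kappa)=j$. Every
term of the second sum in \eqref{eq:split} vanishes, by \eqref{eq:vanish} for $I^+$ and
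$\kappa$. The first sum is then $g(\lambda)u$, and \eqref{eq:adjoint} equals
$\sqrt{g(\lambda)/g(\kappa)}\,u$.

Now suppose that the box is in a lower row, so that $\dep(\kappa)=j-1$. The second sum in
\eqref{eq:split} is $g(\kappa)u$, by Proposition~\ref{prop:frame} for $I^+$ and $\kappa$.
The first sum is therefore a multiple of $u$. It has no component of a type $\nu$ of depth
$j$, so it contributes nothing to \eqref{eq:adjoint}. Hence \eqref{eq:adjoint} equals
$\sqrt{g(\kappa)/g(\lambda)}\,u$, which proves \eqref{eq:diag}.

Since $C_i\Theta_I$ and $\Theta_{I^+}$ are isometries, \eqref{eq:diag} gives
\[ \|C_i\Theta_Iv-\Theta_{I^+}v\|^2
   =2\sum_{\lambda,\kappa}\Big(1-\sqrt{r(\lambda,\kappa)}\Big)\|v_{\lambda,\kappa}\|^2 . \]
As $1-\sqrt r\le1-r$ for $r\in[0,1]$, the result follows from Lemma~\ref{lem:ratio}.
\end{proof}

\subsection{Restricting to a sample}
Fix $N$ with $2\le N\le n$. Let $\widetilde\cM$ be the space of functions from
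$\Inj([N],[n])$ to $\cM_N$, with squared norm the uniform average over
$\rho\in\Inj([N],[n])$. Operators on $\cM_N$ act on $\widetilde\cM$ separately for each
$\rho$. Define $\Res:\cM_n\to\widetilde\cM$ by
\[ \big((\Res F)(\rho)\big)_D(h):=F_D(\rho\circ h),\qquad h\in\Inj(D,[N]). \]
For fixed $h$, the injection $\rho\circ h$ is uniform in $\Inj(D,[n])$. So $\Res$ is an
isometry on the sectors of size at most $N$, and it is zero on the larger sectors.

\begin{lemma}\label{lem:sample}
If $F\in\cM_n$ is supported on sectors of size at most $N/2$, then for every position $i$,
\[ \|C_i\,\Res F-\Res\,C_iF\|^2\le\frac4N\,\|F\|^2 . \]
\end{lemma}

\begin{proof}
For $D\not\ni i$, the components of the difference in the sectors $D$ and $D^+$ are
$\Delta_D$ and $-\Delta_D$, where
\[ \Delta_D:=\Pi\,\Res F_{D^+}-\Res\,\Pi F_{D^+}. \]
This vanishes unless $|D|<N/2$. Fix $h\in\Inj(D,[N])$ and condition on $b=\rho\circ h$.
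For $z\in[n]\setminus b(D)$, let $\phi(z)$ be the value of $F_{D^+}$ at the extension of
$b$ that sends $i$ to $z$. The second term of $\Delta_D$ is the mean of $\phi$. The first
term is its mean over $\rho([N]\setminus h(D))$, which is a uniformly random subset of
$[n]\setminus b(D)$ of size $N-|D|$.

In sampling without replacement, the inner product of two distinct centered draws has
non-positive expectation. Hence the mean squared difference of the two terms is at most
$\EE_z\|\phi(z)\|^2/(N-|D|)$. Averaging over $b$ and $h$ gives
$\|\Delta_D\|^2\le\frac2N\|F_{D^+}\|^2$, and it remains to add up the sectors.
\end{proof}

\section{Classical simulation of symmetric algorithms}\label{sec:simulation}

We first combine the two lemmas of the previous section. Put $J_I:=\Res\circ\Theta_I$. For
$I=\{i_1<\cdots<i_q\}$, let $C_I:=C_{i_q}\cdots C_{i_1}$.

\begin{proposition}\label{prop:combined}
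Suppose $T\ge1$ and $8kT\le N\le n$. If $|I|\le k$ and $v\in\cH_{\le kT}$, then
$\|J_Iv\|=\|v\|$ and
\[ \|C_IJ_\emptyset v-J_Iv\|\le\frac{4k}{\sqrt N}\,\|v\| . \]
\end{proposition}

\begin{proof}
The vector $\Theta_Iv$ is supported on sectors of size at most $kT+k\le N/2$, which gives
the first claim. Now let $|I|<k$ and $i\notin I$. Then
\[ C_iJ_Iv-J_{I^+}v=(C_i\,\Res-\Res\,C_i)\Theta_Iv+\Res\,(C_i\Theta_I-\Theta_{I^+})v . \]
The first term has norm at most $2\|v\|/\sqrt N$ by Lemma~\ref{lem:sample}. For the second
term, we use Lemma~\ref{lem:open} with $d=kT$. Here $m=n-|I|\ge7kT$ and
$m-2d\ge N-3kT\ge N/2$. Since $\Res$ is a contraction, this term also has norm at most
$2\|v\|/\sqrt N$. As each $C_i$ is unitary, adding the elements of $I$ one at a time gives
the second claim.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\cA$ be a quantum algorithm that makes $T\ge1$ queries to an array $[n]^k\to\Sigma$,
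and let $1\le N\le n$. There is a map $\cS$ from arrays $[N]^k\to\Sigma$ to distributions
on the outputs of $\cA$ such that, for every array $x$,
\[ d_{\textup{TV}}\big(\EE_\pi\,\cA(x^\pi),\ \EE_\rho\,\cS(x^\rho)\big)
   \le\frac{8kT}{\sqrt N}, \]
where $\pi\in\fS_n$ and $\rho\in\Inj([N],[n])$ are uniformly random.
\end{theorem}

\begin{proof}
If $N<8kT$, then the bound exceeds one, so we may assume that $N\ge8kT$. The maps
$\Theta_I$, $\Res$ and $C_i$ act as the identity on the factor $\cW$. They therefore
commute with the $U_t$, with the projections onto the $\cW_\bi$, and with the final
measurement.

We first define $\cS(y)$ for an array $y:[N]^k\to\Sigma$. Let $\bi\in[n]^k$, and let $I$
be its set of entries. On the $\cW_\bi$-valued elements of $\cM_N$, define a unitary
$A_{\bi,y}$ by
\[ (A_{\bi,y}F)_D(h):=\begin{cases}
O_{\bi,\,y(h(\bi))}\,F_D(h)&\text{if }D\supseteq I,\\
F_D(h)&\text{otherwise},
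\end{cases} \]
where $h$ is applied to $\bi$ entrywise. Let $B_y$ be the unitary on $\cM_N$ that acts on
the $\cW_\bi$-valued elements as $C_I^{-1}A_{\bi,y}C_I$, for every $\bi$. Let
$\varphi_0\in\cM_N$ equal $w_0$ in the sector $\emptyset$ and zero elsewhere, and put
$\varphi_t(y):=U_tB_y\,\varphi_{t-1}(y)$. We define $\cS(y)$ to be the distribution
obtained by applying the final measurement of $\cA$ to the unit vector $\varphi_T(y)$.

Now fix $x$. Let $O$ be the unitary on $\cH$ that performs a query to $x^\pi$ at each
$\pi$. Let $A_\bi$ and $B$ be the operators on $\widetilde\cM$ that act as
$A_{\bi,x^\rho}$ and $B_{x^\rho}$ at each $\rho$.

Suppose that $v\in\cH$ takes values in $\cW_\bi$. On such vectors, $O$ is multiplication
by a matrix that depends only on $\pi|_I$. So it commutes with $\fS_{[n]\setminus I}$, and
hence with the isotypic projections of this group and with $P_D$ for all $D\supseteq I$.
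When $\pi|_D=\rho\circ h$, we have $x^\pi(\bi)=x^\rho(h(\bi))$. These two facts give the
exact identity
\[ J_I\,Ov=A_\bi\,J_Iv . \]
If both $v$ and $Ov$ lie in $\cH_{\le kT}$, then Proposition~\ref{prop:combined} yields
\begin{align*}
\|BJ_\emptyset v-J_\emptyset Ov\|
&=\|A_\bi C_IJ_\emptyset v-C_IJ_\emptyset Ov\|\\
&\le\|C_IJ_\emptyset v-J_Iv\|+\|J_IOv-C_IJ_\emptyset Ov\|
 \le\frac{8k}{\sqrt N}\,\|v\| .
\end{align*}
The errors for different $\bi$ take values in the orthogonal spaces $\cW_\bi$. Hence the
same bound holds for every $v$ with $v,Ov\in\cH_{\le kT}$.

Let $\psi_t=U_tO\psi_{t-1}$ be as in Lemma~\ref{lem:degree}, and define
$\widetilde\varphi_t\in\widetilde\cM$ by $\widetilde\varphi_t(\rho):=\varphi_t(x^\rho)$.
Then $\widetilde\varphi_0=J_\emptyset\psi_0$. For $1\le t\le T$, both $\psi_{t-1}$ and
$O\psi_{t-1}$ lie in $\cH_{\le kT}$, and so
\begin{align*}
\|\widetilde\varphi_t-J_\emptyset\psi_t\|
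&=\|B\widetilde\varphi_{t-1}-J_\emptyset O\psi_{t-1}\|\\
&\le\|\widetilde\varphi_{t-1}-J_\emptyset\psi_{t-1}\|+\frac{8k}{\sqrt N}.
\end{align*}
Thus $\|\widetilde\varphi_T-J_\emptyset\psi_T\|\le8kT/\sqrt N$.

Measuring $\widetilde\varphi_T$ gives $\EE_\rho\,\cS(x^\rho)$. Measuring
$J_\emptyset\psi_T$ gives $\EE_\pi\,\cA(x^\pi)$, because $J_\emptyset$ is an isometry on
$\cH_{\le kT}$ that commutes with the measurement. Finally, the total variation distance
between the results of measuring two unit vectors is at most the distance between the
vectors.
\end{proof}

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that every symmetric function $f$ can be computed
with error at most $1/3$ by a classical algorithm that chooses at most $Ck^2Q(f)^2$
elements of $[n]$ uniformly at random and reads the array that they induce. In particular,
$R(f)\le(Ck^2Q(f)^2)^k$.
\end{corollary}

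\begin{proof}
We may assume that $Q(f)\ge1$. By a majority vote, there is a quantum algorithm for $f$
with error at most $1/6$ and $T=O(Q(f))$ queries. Put $N=(48kT)^2$. If $n<N$, we read the
whole input. Otherwise, we read $x^\rho$ for a random $\rho$ and output a sample from
$\cS(x^\rho)$. Since $f$ is symmetric, $\EE_\pi\,\cA(x^\pi)$ gives mass at least $5/6$ to
$f(x)$. By Theorem~\ref{thm:main}, our output equals $f(x)$ with probability at least
$5/6-1/6=2/3$.
\end{proof}

\section{Examples}\label{sec:examples}

We spell out the two cases of Corollary~\ref{cor:main} that were discussed in the
Introduction. In both, the classical algorithm is non-adaptive.

\subsection{Permutation-invariant functions}
Taking $k=1$ settles the conjecture of Aaronson and Ambainis.

\begin{theorem}\label{thm:AA}
If a partial function $f$ on $\Sigma^n$ is invariant under permutations of the $n$
coordinates, then $R(f)=O(Q(f)^2)$, with a constant independent of $n$ and $\Sigma$.
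\end{theorem}

This is optimal, since the OR of $n$ bits has $R=\Omega(n)$ and $Q=O(\sqrt n)$
\cite{Grover}. Read in the other direction, the theorem turns lower bounds on sample
complexity into quantum lower bounds in the standard oracle model. If $f$ cannot be
computed from fewer than $s$ random entries of the input, then $Q(f)=\Omega(\sqrt s)$.

The collision algorithm of \cite{BHT} is no obstacle here. Although our simulation uses
only $N$ vertices, each sector of $\cM_N$ consists of functions on \emph{injections}, so
no sector assigns the same vertex to two positions.

\subsection{Graph and hypergraph properties}
The hypergraph induced on $N$ vertices is determined by $\binom Nk$ queries, and so we
obtain the following.

\begin{theorem}\label{thm:hypergraph}
For fixed $k$, every partial property $f$ of $k$-uniform hypergraphs satisfies
$R(f)=O(Q(f)^{2k})$. In particular, $R(f)=O(Q(f)^4)$ for graph properties in the adjacency
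matrix model.
\end{theorem}

For instance, testing a graph property in the dense model is a symmetric promise problem.
Goldreich and Trevisan \cite{GT} showed that a classical tester with $T$ queries can be
replaced by one that inspects a random induced subgraph on $O(T)$ vertices. By
Corollary~\ref{cor:main}, the same holds for quantum testers with $O(T^2)$ vertices.

\section{An example needing the exponent $2k$}\label{sec:separation}

We now show that the exponent in Theorem~\ref{thm:hypergraph} cannot be lowered. We give
each of $m$ vertices a name that is cheap to read, and store a hard instance of an
unstructured problem on the $k$-subsets of these vertices. A quantum algorithm can find a
vertex from its name by Grover search. The hard instance comes from the following result
of Bansal and Sinha, and of Sherstov, Storozhenko and Wu.

\begin{theorem}[\cite{BS,SSW}]\label{thm:forrelation}
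For every $\gamma>0$ and all large $M$, there is a partial Boolean function $f_0$ on $M$
bits with $Q(f_0)=O_\gamma(1)$ and $R(f_0)=\Omega_\gamma(M^{1-\gamma})$.
\end{theorem}

\begin{theorem}\label{thm:separation}
For every $k\ge2$ and $\delta>0$, there are partial properties $f$ of $k$-uniform
hypergraphs, with $R(f)$ arbitrarily large, such that $R(f)\ge Q(f)^{2k-\delta}$.
\end{theorem}

\begin{proof}
Fix $\gamma>0$ with $2k\gamma<\delta$, and let $\ell\to\infty$. Put $m=2^\ell$ and
$s=\ell^2$. Let $X$ be the set of strings $a=(a_0,\ldots,a_{\ell-1})\in\{0,1\}^\ell$. Take
$f_0$ from Theorem~\ref{thm:forrelation}, with its input bits indexed by $\binom Xk$. Let
$Z_0,\ldots,Z_\ell$ be further disjoint sets of $sm$ vertices each, and give the vertices
of $Z_j$ weight $j$. For $y$ in the domain of $f_0$, let $H_y$ be the hypergraph on
$X\cup Z_0\cup\cdots\cup Z_\ell$ with the following edges:
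\begin{enumerate}
\item the $k$-subsets of $Z_0\cup\cdots\cup Z_\ell$ of total weight at least $\ell$;
\item the sets $\{a\}\cup S$, where $a\in X$ and $S$ is a $(k-1)$-subset of some $Z_j$
with $j<\ell$ and $a_j=1$;
\item the $k$-subsets $e$ of $X$ with $y_e=1$.
\end{enumerate}
It has $n=m+(\ell+1)sm=O(\ell^3m)$ vertices. We describe a quantum algorithm that computes
$f_0(y)$ from any relabeled copy of $H_y$.

First, choose $s$ vertices at random and read the hypergraph that they induce. The sample
meets $X$ with probability at most $sm/n\le1/(\ell+1)$. Its expected intersection with
each $Z_j$ has size $(1+o(1))\ell$. By the Chernoff bound, with probability $1-o(1)$ the
sample avoids $X$ and contains at least $k+1$ vertices of every $Z_j$. Assume that this
happens.

In the sampled hypergraph, vertices of equal weight have equal degree. Moreover,
$u'\in Z_{j+1}$ has larger degree than $u\in Z_j$. Indeed, any $(k-1)$-set avoiding $u$
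and $u'$ that forms an edge with $u$ also forms an edge with $u'$. On the other hand, the
sample contains such a set consisting of one vertex of weight $\ell-j-1$ and $k-2$
vertices of weight zero, and this set forms an edge with $u'$ but not with $u$. So sorting
by degree reveals the weights, and we may choose a $(k-1)$-subset $S_j$ of each $Z_j$.

A vertex $v\notin S_0\cup\cdots\cup S_\ell$ lies in $X$ if and only if $\{v\}\cup S_\ell$
is not an edge. In that case, the $j$th bit of its name is one if and only if
$\{v\}\cup S_j$ is an edge. Hence $O(\ell)$ queries decide whether a given vertex has the
name $a$. Exactly one vertex does, so exact Grover search \cite{BHMT} finds it with
certainty using $O(\ell\sqrt n)$ queries. This can be done in superposition over $a$. To
query $y_e$, we find the $k$ vertices named in $e$, query that $k$-set, and run the
searches in reverse.

Running an algorithm for $f_0$ with error $1/6$ in this way computes $f_0(y)$ with error
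at most $1/3$. The number of queries is
\[ \binom sk+O(\ell\sqrt n)=m^{1/2+o(1)} . \]
In particular, $f_0(y)$ is determined by the isomorphism class of $H_y$. So we may define
a partial hypergraph property $f$ by giving it the value $f_0(y)$ on all copies of $H_y$,
and then $Q(f)\le m^{1/2+o(1)}$. Each query to $H_y$ can be answered with at most one
query to $y$, so $R(f)\ge R(f_0)=\Omega(m^{k(1-\gamma)})$. Since
$2k(1-\gamma)>2k-\delta$, the theorem follows.
\end{proof}

\section{Summary and Discussion}\label{sec:discussion}

Given a quantum algorithm with $T$ queries for a symmetric problem, our classical
algorithm proceeds as follows.
\begin{enumerate}
\item Choose $N=O(k^2T^2)$ random vertices, and read the array $y$ that they induce.
\item Replace each query by the unitary $B_y$ on $\cM_N$, which opens the queried
positions with the operators $C_i$, consults $y$, and closes them again.
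\item Compute the resulting state, and sample from its measurement distribution.
\end{enumerate}
Each use of an operator $C_i$ causes two errors. One comes from the change in the frame
constant and has size $O(n^{-1/2})$. The other comes from sampling and has size
$O(N^{-1/2})$. Neither grows with the number of earlier queries, which is why $N=O(T^2)$
is enough for fixed $k$. Only the first step makes queries, and we make no claim about the
running time of the other two.

The main theorem can also be read in the language of \cite{RSST}. On the $k$-subset
hypercube, the symmetrized acceptance probability of a $T$-query algorithm is a symmetric
sum of squares of polynomials of degree at most $T$ \cite{BBCMW}. The results of
\cite{RSST} express it exactly through flags on at most $kT$ vertices, with no bound on
the coefficients. Theorem~\ref{thm:main} approximates it by a combination of induced
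densities on $O(k^2T^2)$ vertices in which every coefficient lies in $[0,1]$. This bound
on the coefficients is what makes the expression a classical algorithm.

Finally, we mention two questions that our argument leaves open. The proof handles one
query at a time, so it does not apply to an arbitrary bounded polynomial, and we do not
know whether Theorem~\ref{thm:AA} holds with approximate degree in place of $Q(f)$. Also,
the properties in Section~\ref{sec:separation} rely on a promise, so they do not determine
the optimal exponent for total graph properties.

\appendix
\section{Proof of Lemma~\ref{lem:ratio}}\label{app}

Let $j=\dep(\lambda)\le d$ and $\mu=(\lambda_2,\lambda_3,\ldots)\vdash j$. For
$1\le c\le\mu_1$, put $a_c:=\lambda_1-c+1$. Since $\lambda_1=m-j$ and $c\le j$, we have
$a_c\ge m-2d+1\ge2$. By \eqref{eq:g}, $g(\lambda)=\prod_c(a_c+\mu'_c)/a_c$.

Suppose that the box is removed from the first row. Then $\mu$ is unchanged and every
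$a_c$ decreases by one, so
\[ r(\lambda,\kappa)=\prod_{c=1}^{\mu_1}\frac{(a_c+\mu'_c)(a_c-1)}{a_c\,(a_c-1+\mu'_c)}
   =\prod_{c=1}^{\mu_1}\Big(1-\frac{\mu'_c}{a_c\,(a_c-1+\mu'_c)}\Big). \]
Each factor lies in $(0,1]$, and $\mu'_c\ge1$. Using $\sum_c\mu'_c=j\le d\le m-2d$, we
obtain
\[ 0\le1-r(\lambda,\kappa)\le\sum_{c=1}^{\mu_1}\frac{\mu'_c}{a_c^2}
   \le\frac{d}{(m-2d)^2}\le\frac1{m-2d}. \]

Suppose instead that the box is removed from column $c$ of $\mu$. Then the $a_c$ are
unchanged, and only the factor indexed by $c$ is affected. Hence
\[ r(\lambda,\kappa)=\frac{a_c+\mu'_c-1}{a_c+\mu'_c},\qquad\text{and so}\qquad
   0\le1-r(\lambda,\kappa)=\frac1{a_c+\mu'_c}\le\frac1{m-2d}. \]
This completes the proof.\qed

\end{document}
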